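\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\ssupp}{\mathit{ss}}
\newcommand{\nss}{\mathit{ss}^{\circ}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[The Weinstein conjecture in cotangent bundles]{Wrapped sheaves and the Weinstein conjecture in cotangent bundles}
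\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using wrapped sheaves on the fundamental groupoid, we study closed characteristics in cotangent bundles.
Over a closed base, we show that a hypersurface of restricted contact type has either a contractible closed Reeb orbit or one in every nontrivial free homotopy class.
We deduce that Weinstein's conjecture, with its original hypothesis of vanishing first cohomology, holds in the cotangent bundle of every manifold.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper has two goals. The first is to prove the Weinstein conjecture, in the form in which Weinstein posed it~\cite{W}, for hypersurfaces in the cotangent bundle of an arbitrary manifold. The second is to locate the resulting closed orbits in free homotopy classes. For hypersurfaces of restricted contact type, we remove both the assumption of Hofer--Viterbo~\cite{HV} that the hypersurface encloses the zero-section, and the assumption of Viterbo~\cite{V97} that the base is simply connected.

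Our starting point is Nadler's idea~\cite{N} that the wrapping of Floer theory appears in sheaf theory once one admits sheaves of infinite rank. We wrap the diagonal around the given hypersurface, and show that the result is a local system, possibly of infinite rank, on the fundamental groupoid of the base. Contractible orbits are seen by one part of this local system, and the other orbits by other parts. Since a local system on a connected space that vanishes somewhere vanishes everywhere, the two kinds of orbit constrain each other.

\subsection{Closed characteristics}

Let $N$ be a connected smooth manifold of dimension $n$, without boundary. Equip $T^*N$ with the forms $\lambda = p\,dx$ and $\omega = d\lambda$.

By a {\em hypersurface of contact type} $(\Sigma,\alpha)$, we mean a closed connected hypersurface $\Sigma\subset T^*N$ with a contact form $\alpha$ such that $d\alpha=\omega|_\Sigma$. Its closed characteristics are the images of the closed orbits of the Reeb field of $\alpha$. We allow closed Reeb orbits to be multiply covered, and call them {\em contractible} if they are so in $T^*N$. Set
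$$
\beta = [\lambda|_\Sigma-\alpha]\in H^1(\Sigma;\R).
$$
One says that $(\Sigma,\alpha)$ is of {\em restricted contact type} if $\alpha$ extends to a primitive of $\omega$ on $T^*N$. Equivalently, $\beta$ is pulled back from $H^1(N;\R)$.

Weinstein~\cite{W} conjectured that a hypersurface of contact type in a symplectic manifold carries a closed characteristic provided $H^1(\Sigma;\R)=0$. Later authors usually drop this proviso. Viterbo~\cite{V87} proved the conjecture in $\R^{2n}$, and the theorem of Taubes~\cite{Tau} covers $n=2$.

For cotangent bundles of higher dimension, beyond the results of~\cite{HV,V97} recalled above, one can appeal to finiteness of the Hofer--Zehnder capacity of the disk bundle. This was established by Irie~\cite{I} under a condition on the loop product, satisfied for suitable circle actions; by Albers--Frauenfelder--Oancea~\cite{AFO} when the Hurewicz map $\pi_2(N)\to H_2(N;\Z)$ is nonzero; and by Frauenfelder--Pajitnov~\cite{FP} when $N$ is rationally inessential. To our knowledge, the question has remained open for a hyperbolic base of dimension at least three, even when $H^1(\Sigma;\R)=0$.

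Our main result makes no assumption on the base or on the position of the hypersurface.

\begin{thm}[Theorem~\ref{thm:weinstein} below]\label{thm:introweinstein}
Let $(\Sigma,\alpha)$ be a hypersurface of contact type in $T^*N$. Suppose $\beta$ vanishes on every loop in $\Sigma$ that is contractible in $T^*N$. Then $\Sigma$ carries a closed characteristic.

This applies in particular if $H^1(\Sigma;\R)=0$, if $\Sigma$ is of restricted contact type, or if $\pi_1(\Sigma)\to\pi_1(N)$ is injective.
\end{thm}

We obtain it from the following more precise statement. For a free homotopy class $g$ of loops in a closed Riemannian manifold, write $\ell(g)$ for the length of a shortest representative.

\begin{thm}[Theorem~\ref{thm:alternative} below]\label{thm:introalternative}
Let $N$ be closed with $n\geq 2$, and let $(\Sigma,\alpha)$ be of restricted contact type with no contractible closed Reeb orbit. Then there is a constant $B$ such that every nontrivial free homotopy class $g$ of $N$ contains the projection of a closed Reeb orbit of period at most $B\,\ell(g)$.
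\end{thm}

One can compare this with the theorems of Biran--Polterovich--Salamon~\cite{BPS} and Weber~\cite{Web}, which produce orbits in all classes for Hamiltonians that are large along the entire zero-section. Here the absence of contractible orbits takes the place of that assumption.

\begin{remark}
Theorem~\ref{thm:introalternative} says nothing when $N$ is simply connected, and at that point the proof of Theorem~\ref{thm:introweinstein} quotes~\cite{V97}. We do not treat hypersurfaces for which $\beta$ is nonzero on a loop contractible in $T^*N$. Thus we settle Weinstein's original formulation for cotangent bundles, but not the version with no condition on $\beta$. We also make no claim about the Hofer--Zehnder capacity.
\end{remark}

\subsection{Wrapped sheaves}

Nadler~\cite{N} defines wrapped sheaves as the compact objects among sheaves of arbitrary rank with prescribed singular support. They are generated by objects corepresenting microstalks. Ganatra--Pardon--Shende~\cite{GPS} proved that they model wrapped Fukaya categories, and Kuo~\cite{Kuo} showed that they can be constructed as colimits along positive isotopies. We need only the case where the singular support is the zero-section. There the generator is the local system of chains on paths issuing from a point, which we call the {\em wrapped skyscraper}.

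Here is an outline of the proof of Theorem~\ref{thm:introalternative}. Let $\Pi\to N\times N$ be the covering space of homotopy classes of paths. It is connected, while the preimage of the diagonal has one component $\Delta_g$ for each free homotopy class $g$. We quantize the flow of a Hamiltonian that rises from $0$ to $1$ across a collar of $\Sigma$, and slice the result at a fixed large value of the action. This gives a direct system of sheaves $\cM_s$ on $\Pi$, indexed by time, with colimit $\cM_\infty$. We then establish three facts.

\begin{enumerate}
\item Since $\Sigma$ is of restricted contact type, $\cM_\infty$ is locally constant on all of $\Pi$.
\item If there is no contractible orbit, then $\cM_\infty$ is nonzero along the constant paths.
\item If there is no orbit in a nontrivial class $g$, then $\cM_\infty$ pairs to zero with the wrapped skyscrapers of $\Delta_g$, and so vanishes along $\Delta_g$.
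\end{enumerate}
By (1), the conclusions of (2) and (3) are incompatible. The bound on periods comes from a quantitative form of (1).

\begin{remark}
Several of the techniques are borrowed. Detecting closed orbits by restricting a sheaf kernel to the diagonal goes back to Tamarkin~\cite{Tam} and Chiu~\cite{Ch}, and was related to symplectic cohomology by Kuo--Shende--Zhang~\cite{KSZ}. Propagation arguments for sheaves with singular support in a round cone are used by Guillermou--Vichery~\cite{GVic}, and lens-shaped test sheaves by Guillermou--Viterbo~\cite{GVit}. Local coefficients are used to find orbits and chords in~\cite{AFO,BCS}. Finally, the all-or-nothing behavior of $\cM_\infty$ has a precedent in the results of Lazarev--Sylvan~\cite{LS} on Weinstein subdomains of cotangent bundles of simply connected manifolds. The new step is to use (1) to pass between free homotopy classes.
\end{remark}

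\section{Sheaves}

This section collects the sheaf theory we need. Symplectic geometry enters only in the next one.

\subsection{Setup}

Fix a field $k$. A {\em sheaf} on a smooth manifold $Y$ means an object of the unbounded derived dg category of sheaves of $k$-vector spaces. We impose no constructibility, and all functors and colimits are derived. For $Z\subset Y$ locally closed, $k_Z$ denotes the constant sheaf on $Z$ extended by zero, and $F_Z=F\otimes k_Z$. We write $\omega_Y$ for the dualizing complex.

Following the terminology of~\cite{N}, a {\em large local system} is a sheaf whose cohomology sheaves are locally constant, of any rank and in any range of degrees.

Let $\ssupp(F)\subset T^*Y$ be the singular support of a sheaf $F$, and let $\nss(F)$ be the set of its nonzero covectors. On a product $Y\times I$ with an open interval, we write $s$ for the coordinate on $I$ and $\sigma$ for the dual coordinate. We will use the following standard properties from~\cite{KS}; see~\cite{RS} for the passage to unbounded complexes.

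\begin{enumerate}
\item[(S1)] \cite[Proposition 5.4.5]{KS} A sheaf $F$ is a large local system if and only if $\nss(F)=\emptyset$. A sheaf on $Y\times I$ with singular support in $\{\sigma=0\}$ is pulled back from $Y$.
\item[(S2)] \cite[Proposition 5.1.3, Exercise V.7]{KS} The sheaves with singular support in a given closed conic set are closed under cones and colimits. In particular, tensoring with a large local system does not enlarge singular support.
\item[(S3)] \cite[Proposition 5.4.4]{KS} Let $\varphi:Y'\to Y$ be proper on the support of $F$. If $\zeta\in \ssupp(\varphi_*F)$ lies over $y$, then $d\varphi_{y'}^*\zeta\in\ssupp(F)$ for some $y'\in\varphi^{-1}(y)$.
\item[(S4)] \cite[Proposition 5.4.13]{KS} Let $\varphi:Y'\to Y$ be non-characteristic for $F$, meaning that no element of $\nss(F)$ pulls back to zero. Then $\ssupp(\varphi^*F)$ consists of pullbacks of elements of $\ssupp(F)$, and the natural map $\varphi^*F\otimes\omega_{Y'/Y}\to\varphi^!F$ is an isomorphism.
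\end{enumerate}

\subsection{Wrapped skyscrapers}

Fix $y\in Y$. Let $E\to Y$ be the endpoint fibration on the space of paths starting at $y$. The {\em wrapped skyscraper} $\cU_y$ is the large local system of chains on its fibers. It corepresents the stalk at $y$ among large local systems, as in~\cite{N}.

Consider the functor
$$
W_y(F)=\Gamma_c(Y,F\otimes\cU_y\otimes\omega_Y).
$$
For a large local system $\cP$ and an open set $O\subset Y$, Poincar\'e duality identifies $W_y(\cP_O)$ with homology with local coefficients:
\begin{equation}\label{eq:pairing}
W_y(\cP_O)\simeq C_*(O;\cP\otimes\cU_y)\simeq C_*(E|_O;\cP).
\end{equation}
This is natural in $\cP$ and $O$. Since $E$ is contractible, the inclusion of the constant path induces an isomorphism $\cP_y\simeq W_y(\cP)$.

\begin{lemma}\label{lem:skyscraper}
Suppose $W_y(F)\simeq 0$. Then every map from $F$ to a large local system $\cP$ induces the zero map $H^*(F_y)\to H^*(\cP_y)$.
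\end{lemma}

\begin{proof}
A class $e\in H^i(F_y)$ is represented by a map $k_O[-i]\to F$, for a small open ball $O$ around $y$. Apply $W_y$ to the composite $k_O[-i]\to F\to\cP$. Under~\eqref{eq:pairing}, the resulting map sends the class of the constant path to the image of $e$ in $H^i(\cP_y)$. But it factors through $W_y(F)\simeq 0$.
\end{proof}

\subsection{Continuation}\label{s:continuation}

Let $I$ be an open interval with left endpoint $s_0\geq-\infty$, and let $\pr:Y\times I\to Y$ be the projection. For a sheaf $\cM$ on $Y\times I$, write $\cM_s$ for its restriction to $Y\times\{s\}$.

\begin{defn}
A sheaf $\cM$ on $Y\times I$ is {\em monotone} if $\ssupp(\cM)\subset\{\sigma\leq0\}$.
\end{defn}

\begin{lemma}\label{lem:halfopen}
If $\cM$ is monotone, then $\Gamma_c(\{y\}\times(s_0,b],\cM)\simeq0$ for all $y\in Y$ and $b\in I$.
\end{lemma}

\begin{proof}
By~\cite[Corollary 6.4.4]{KS}, the restriction of $\cM$ to $\{y\}\times I$ again has singular support in $\{\sigma\leq 0\}$. For $a<b$ in $I$, the microlocal Morse lemma~\cite[Proposition 5.4.17]{KS} shows that restriction of its sections from $[a,b]$ to $\{a\}$ is an isomorphism. So its compactly supported sections over $(a,b]$ vanish. Now take the colimit as $a\to s_0$.
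\end{proof}

By the lemma and base change, the connecting map for the decomposition $(s_0,b]=(s_0,b)\sqcup\{b\}$ is an isomorphism
$$
\cM_b\simeq \pr_!(\cM_{Y\times(s_0,b)})[1].
$$
Inclusions of open intervals therefore make the $\cM_s$ into a direct system. Its maps $\cM_a\to\cM_b$, for $a\leq b$, are the {\em continuation maps} (compare~\cite{GKS,Kuo}), and its colimit is
$$
\cM_\infty=\pr_!\cM[1].
$$
Continuation maps are natural in $\cM$, commute with pullback in $Y$, and are unchanged when $I$ is shrunk. They are isomorphisms when $\cM$ is pulled back from $Y$.

The unit of the adjunction between $\pr_!$ and $\pr^!=\pr^*[1]$ is a map
\begin{equation}\label{eq:nu}
\nu:\cM\longrightarrow\pr^*\cM_\infty .
\end{equation}
Since $\pr_!\nu$ is an isomorphism, naturality shows that the restrictions $\nu_s:\cM_s\to\cM_\infty$ exhibit $\cM_\infty$ as the colimit of the direct system.

\subsection{Lipschitz families}

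Now let $Y$ be a connected Riemannian manifold, and take $I=(s_0,\infty)$. Write covectors on $Y\times I$ as $(\zeta,\sigma)$.

\begin{defn}
For $A>0$, a sheaf $\cM$ on $Y\times I$ is {\em $A$-Lipschitz} if
$$
\ssupp(\cM)\subset\{|\zeta|\leq -A\sigma\}.
$$
Such a sheaf is monotone. We call a point $(y,s)$ {\em visible} if $\nu$ is nonzero on the cohomology of the stalk at $(y,s)$.
\end{defn}

\begin{prop}\label{prop:lipschitz}
Let $\cM$ be $A$-Lipschitz.

1) The colimit $\cM_\infty$ is a large local system.

2) If $\cM_\infty\not\simeq0$, then there is a visible point.

3) If $(y,s)$ is visible and $s'-s>A\,d(y,y')$, then $(y',s')$ is visible.
\end{prop}

\begin{proof}
1) The assertion is local, so we may assume there is a bounded smooth function $w$ on $Y$ with $|dw|>A$ everywhere. Choose $s_1$ with $s_1-|w|>s_0$. By Lemma~\ref{lem:halfopen}, restricting $\cM$ to the open set $\{s>s_1+w\}$ does not change $\pr_!\cM$. The change of coordinate $s\mapsto s-w(y)$ identifies this set with $Y\times(s_1,\infty)$ and preserves monotonicity. The same holds with $-w$ in place of $w$. Hence for either sign,
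$$
\cM_\infty\simeq\colim_{j\to\infty}\cM|_{\{s=j\pm w\}} .
$$

A covector $(\zeta,\sigma)\in\nss(\cM)$ has $\sigma<0$. Its pullback to the graph $\{s=j\pm w\}$ is $\zeta\pm\sigma\,dw$, which is nonzero and lies in the closed cone
$$
C_\pm=\{c(\zeta'\mp dw)\,:\,c\geq0,\ |\zeta'|\leq A\}\subset T^*Y.
$$
By (S4) and (S2), we obtain $\ssupp(\cM_\infty)\subset C_+\cap C_-$. The inner product with $dw$ is negative on the nonzero elements of $C_+$, and positive on those of $C_-$. So the intersection is the zero-section, and (S1) applies.

2) The cohomology of the stalk of $\cM_\infty$ at $y$ is the filtered colimit of the $H^*(\cM_{(y,s)})$.

3) Choose an open interval $J$ with $[s,s']\subset J\subset I$, and a smooth path $c:J\to Y$ with $c(s)=y$, $c(s')=y'$, and $|\dot c|<1/A$. Let $\varphi:J\to Y\times I$ be its graph. A covector $(\zeta,\sigma)\in\nss(\cM)$ pulls back to $\zeta(\dot c)+\sigma<0$. So $\varphi^*\cM$ is monotone by (S4). Naturality of continuation, applied to $\varphi^*\nu$, gives a commutative square
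$$
\begin{array}{ccc}
\cM_{(y,s)}&\longrightarrow&\cM_{(y',s')}\\
\downarrow&&\downarrow\\
(\cM_\infty)_y&\longrightarrow&(\cM_\infty)_{y'}
\end{array}
$$
The bottom arrow is an isomorphism by 1). The left arrow is nonzero on cohomology, and hence so is the right one.
\end{proof}

\section{Wrapping the diagonal}\label{s:wrapping}

Throughout this section, $N$ is a closed connected Riemannian manifold of dimension $n\geq2$, and $(\Sigma,\alpha)$ is of restricted contact type.

\subsection{The Hamiltonian}\label{s:hamiltonian}

Choose a closed one-form $\theta$ on $N$ whose class pulls back to $\beta$. The translation $(x,p)\mapsto(x,p-\theta_x)$ is a symplectomorphism over $N$. After applying it, we may assume $\beta=0$. There is then a smooth function $f$ on $T^*N$ such that the primitive
$$
\lambda'=\lambda-df
$$
restricts to $\alpha$ on $\Sigma$.

Since $H_{2n-1}(T^*N;\Z/2)=0$, the hypersurface $\Sigma$ bounds a compact domain $U$. The Liouville field of $\lambda'$ is transverse to $\Sigma$ because $\alpha$ is a contact form. It points outward by Stokes' theorem, since $\Sigma$ is connected. Its backward flow gives an embedding $(0,1]\times\Sigma\subset U$, with first coordinate $r$, on which $\lambda'=r\alpha$.

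Fix a smooth function $h:(0,1]\to[0,1]$ such that
\begin{itemize}
\item $h=0$ on $(0,1/4]$ and $h=1$ on $[3/4,1]$;
\item $h'>0$ on $(1/4,3/4)$;
\item $h$ is convex on $(0,1/2]$.
\end{itemize}
Define $H:T^*N\to[0,1]$ to be $h(r)$ on $(0,1]\times\Sigma$, to be $0$ on the rest of $U$, and to be $1$ outside $U$.

Let $X_H$ be its Hamiltonian field, with $\iota_{X_H}\omega=-dH$, and let $\phi^s$ be the flow. On $(0,1]\times\Sigma$, the field $X_H$ is $h'(r)$ times the Reeb field, and elsewhere it vanishes. So the constant trajectories lie in $\{H=0\}\cup\{H=1\}$. A nonconstant trajectory of period $s>0$ is freely homotopic to a closed Reeb orbit of period $s\,h'(r)$.

The function
$$
a=H-\lambda'(X_H)
$$
is constant along trajectories. It equals $h-rh'$ on $(0,1]\times\Sigma$, and equals $H$ wherever $X_H=0$. Set $m=h(1/2)>0$. Convexity gives $h\leq rh'$ for $r\leq1/2$, and therefore
\begin{equation}\label{eq:convex}
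a(z)>0\quad\Longrightarrow\quad H(z)\geq m .
\end{equation}

Finally, fix constants $R>0$ and $t_0$ such that
\begin{equation}\label{eq:constants}
U\subset\{|p|\leq R\},\qquad t_0>\max_U f-\min_U f .
\end{equation}

\subsection{Quantization}

Let $\Pi$ be the manifold of homotopy classes, relative to endpoints, of paths in $N$. Sending a path $\gamma$ from $y$ to $x$ to the pair $(x,y)$ makes $\Pi$ a connected covering space of $N\times N$. We give it the pulled back metric.

For a free homotopy class $g$, let $\Delta_g\subset\Pi$ be the closed submanifold of loops in the class $g$. For the trivial class, we write simply $\Delta$. It is a copy of $N$, while the other $\Delta_g$ may be noncompact.

Set $X=\Pi\times\R$, with points $(\gamma,t)$. Write its covectors as $(\xi,\eta,\tau)$, where $\xi\in T^*_xN$, $\eta\in T_y^*N$, and $\tau$ is dual to $t$.

We will use the following theorem of Guillermou--Kashiwara--Schapira, valid for any manifold $X$.

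\begin{thm}[{\cite[Theorem 3.7, Proposition 3.12]{GKS}}]\label{thm:gks}
Let $G$ be a smooth function on the complement of the zero-section of $T^*X$, positively homogeneous of degree one, with complete Hamiltonian flow $\Phi^s$. There is a functor taking a bounded sheaf $F$ on $X$ to a locally bounded sheaf $\cF$ on $X\times\R$, with $\cF_0\simeq F$ naturally in $F$, such that
$$
\nss(\cF)\subset\{(\Phi^s(v),\,s,\,\sigma=-G(v))\,:\,v\in\nss(F),\ s\in\R\}.
$$
For each $s$, the functor $F\mapsto\cF_s$ is fully faithful.
\end{thm}

The function $\hat H=\tau H(x,\xi/\tau)$ equals $\tau$ where $|\xi|>R|\tau|>0$. It therefore extends smoothly to $\{(\xi,\tau)\neq0\}$. Choose a smooth $\chi:[0,\infty]\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty]$, and set
$$
G=\chi\left(\frac{|\eta|^2}{|\xi|^2+R^2\tau^2}\right)\hat H .
$$
This is smooth away from the zero-section and homogeneous of degree one. Its flow is complete, since it is lifted from the cotangent bundle of the closed manifold $N\times N\times\R/\Z$. We have $G\geq0$ wherever $\tau\geq0$. So if $\ssupp(F)\subset\{\tau\geq0\}$, then the sheaf $\cF$ of Theorem~\ref{thm:gks} is monotone.

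\begin{defn}
Let $\cK$ be the monotone sheaf on $X\times\R$ obtained by applying Theorem~\ref{thm:gks} to $G$ and $\cK_0=k_{\Delta\times[0,\infty)}$. For $s>0$, let $u_s:\cK_0\to\cK_s$ be the continuation map.
\end{defn}

\begin{lemma}\label{lem:ss}
Every element of $\nss(\cK)$, over a point $(\gamma,t,s)$, has one of the following two forms.

(A) There are $\tau>0$ and points $z'=(y,p')$, $z=(x,p)=\phi^s(z')$ such that $\gamma$ is the class of the projected trajectory from $z'$ to $z$, and
$$
t=s\,a(z')+f(z')-f(z),\qquad(\xi,\eta,\tau,\sigma)=\tau\,(p,\,-p',\,1,\,-H(z')).
$$

(B) We have $\gamma\in\Delta$, $t\geq s$, and $(\xi,\eta,\tau,\sigma)=(\xi,-\xi,0,0)$.

The elements of $\nss(\cK_s)$ have the same forms, with $\sigma$ omitted.
\end{lemma}

\begin{proof}
The set $\nss(\cK_0)$ lies over $\Delta$. It consists of the covectors $(\xi,-\xi,\tau)$ with $t=0$, $\tau>0$, together with the nonzero ones with $t\geq0$, $\tau=0$.

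First follow these under the flow of $\hat H$, which fixes $y$, $\eta$, and $\tau$. Near a covector with $\tau=0$, we have $\hat H=\tau$, so the flow is translation in $t$. This gives (B). For $\tau>0$, the point $(x,\xi/\tau)$ moves by $\phi^s$, and
$$
\dot t=\partial_\tau\hat H=H-\lambda(X_H)=a-df(X_H).
$$
Integrating gives (A).

In case (A), either $z=z'$ or both points lie in $U$. So along all of these orbits, we have $|\eta|=|\xi|$ or $|\eta|\leq R\tau$. Hence $G=\hat H$ near them, and they are also orbits of $G$. The first assertion now follows from Theorem~\ref{thm:gks}, and the second from (S4).
\end{proof}

\begin{lemma}\label{lem:support}
For each $s>0$, there are a compact set $C\subset\Pi$ and a constant $c$ such that $\cK_s$ is supported in $C\times[-c,\infty)$.
\end{lemma}

\begin{proof}
Trajectories of bounded duration have bounded length. So by Lemma~\ref{lem:ss}, the part of $\nss(\cK)$ with time parameter in $(-1,s+1)$ lies over a set $C\times[-c,\infty)$, which we may take to contain $\Delta\times[0,\infty)$. Let $O\subset X$ be its complement. By (S1), $\cK$ is locally constant on $O\times(-1,s+1)$. It vanishes on $O\times\{0\}$, and hence on $O\times\{s\}$.
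\end{proof}

\begin{lemma}\label{lem:unit}
For all $s,\epsilon>0$, the restriction of $u_s$ to the open set $\{t<\epsilon\}\subset X$ is nonzero.
\end{lemma}

\begin{proof}
Let $V\subset T^*N$ be the interior of $\{H=0\}$, which is nonempty, and pick $(x_0,p_0)\in V$. Choose coordinates near $x_0$. They give coordinates $(x,y)$ on $\Pi$ near the constant path at $x_0$, in which $\Delta=\{x=y\}$. Set $\psi(x,y)=p_0\cdot(y-x)$. Let $b\geq0$ be a smooth function compactly supported in this chart, with $b(x_0,x_0)>0$. Consider the test sheaf
$$
Q=k_{\{\psi-b\,\leq\, t\,<\,\psi+b\}} .
$$
Over the chart, it is the kernel of the surjection $k_{\{t\geq\psi-b\}}\to k_{\{t\geq\psi+b\}}$. So $\nss(Q)$ lies over the support of $b$, and consists of covectors with $\tau>0$ and $\xi/\tau=p_0\pm\partial_xb$. Taking $b$ to be $C^1$-small with small support, we arrange that $Q$ has compact support in $\{t<\epsilon\}$, and that
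$$
\nss(Q)\subset\{\tau>0,\ (x,\xi/\tau)\in V\}.
$$

The function $G$ vanishes on this open set. Hence the sheaf $\cQ$ attached to $Q$ by Theorem~\ref{thm:gks} has singular support in $\{\sigma=0\}$. By (S1), its continuation map $v_s:Q\to\cQ_s$ is an isomorphism.

The restriction of $Q$ to the closed set $\Delta\times[0,\infty)$ is the constant sheaf on the nonempty relatively open subset $\{0\leq t<b\}$. This gives a nonzero map $e:Q\to\cK_0$. Its image $e_s:\cQ_s\to\cK_s$ is nonzero by full faithfulness. By naturality of continuation,
$$
u_s\circ e=e_s\circ v_s\neq0 .
$$
Since $Q$ is extended by zero from $\{t<\epsilon\}$, the composite $u_s\circ e$ remains nonzero on that set. Therefore so does $u_s$.
\end{proof}

\subsection{The wrapped diagonal}

\begin{defn}
Let $\cM$ be the restriction of $\cK$ to $\{t=t_0,\ s>t_0\}$, regarded as a sheaf on $\Pi\times(t_0,\infty)$. We call $\cM_\infty=\pr_!\cM[1]$ the {\em wrapped diagonal}.
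\end{defn}

The next proposition is where we need the global primitive $f$, and so the assumption of restricted contact type.

\begin{prop}\label{prop:Mlipschitz}
The sheaf $\cM$ is $A$-Lipschitz for $A=2R/m$. In particular, $\cM_\infty$ is a large local system on $\Pi$.
\end{prop}

\begin{proof}
Consider an element of $\nss(\cK)$ with $t=t_0<s$. It cannot be of form (B), so it is of form (A). If $z'$ were outside $U$, we would have $t=s$. Hence $z,z'\in U$, and~\eqref{eq:constants} gives
$$
s\,a(z')=t_0-f(z')+f(z)>0 .
$$
By~\eqref{eq:convex}, we obtain $-\sigma=\tau H(z')\geq m\tau>0$. Thus the restriction defining $\cM$ is non-characteristic, and $|(\xi,\eta)|\leq 2R\tau\leq-A\sigma$. Now apply (S4) and Proposition~\ref{prop:lipschitz}.
\end{proof}

\subsection{Contractible orbits}

\begin{prop}\label{prop:nonzero}
If there is no contractible closed Reeb orbit, then $\cM_\infty\not\simeq0$.
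\end{prop}

\begin{proof}
Let $i:\Delta\times\R\to X$ be the inclusion, and $q:\Delta\times\R\to\R$ the projection, which is proper. For $s>t_0$, set
$$
\cE^s=q_*i^!\cK_s .
$$
Since $\cK_0=i_*q^*k_{[0,\infty)}$, the map $u_s$ is adjoint to a map $\bar u_s:k_{[0,\infty)}\to\cE^s$.

We first describe $\cE^s$ on the interval $(-\infty,s)$. There $\nss(\cK_s)$ has only elements of form (A), so $i$ is non-characteristic. By (S4) and (S3), an element of $\nss(\cE^s)$ over this interval comes from a covector of form (A) with $\gamma\in\Delta$ and $p=p'$. This is a contractible trajectory of period $s$, so it is constant by hypothesis. Then $t=sH(z')$ with $H(z')\in\{0,1\}$, and hence $t=0$. We conclude that, over $(-\infty,s)$,
$$
\nss(\cE^s)\subset\{t=0,\ \tau>0\}.
$$

In particular, $\cE^s$ is constant on $(-\infty,0)$ and on $(0,s)$. By Lemma~\ref{lem:support}, it vanishes on the first of these. Since $-dt$ is not in its singular support at $0$, the map from the stalk at $0$ to nearby stalks with $t>0$ is an isomorphism. So for some complex of vector spaces $E^s$, we have
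$$
\cE^s|_{(-\infty,s)}\simeq E^s\otimes k_{[0,s)} .
$$
On this interval, $\bar u_s$ is thus given by an element of $H^0(E^s)$. This element is nonzero by Lemma~\ref{lem:unit} and adjunction. Therefore the stalk of $\bar u_s$ at $t_0\in(0,s)$ is a nonzero class
$$
e^s\in H^0(\cE^s_{t_0})\simeq H^0(\Delta,\cM_s|_\Delta\otimes\omega_{\Delta/\Pi}).
$$

The last identification comes from (S4) and base change, so it is compatible with continuation maps. For $s\leq s'$, the map $u_{s'}$ is the composite of $u_s$ with continuation, so $e^s$ maps to $e^{s'}$. A compatible family of nonzero classes is nonzero in a filtered colimit. Since $\Delta$ is compact, this colimit is $H^0(\Delta,\cM_\infty|_\Delta\otimes\omega_{\Delta/\Pi})$. Hence $\cM_\infty\not\simeq0$.
\end{proof}

\subsection{Noncontractible orbits}

\begin{prop}\label{prop:vanishing}
Let $g$ be a nontrivial free homotopy class, and let $s>t_0$. Suppose $X_H$ has no trajectory of period $s$ whose projection lies in $g$. Then for every large local system $\cL$ on $\Delta_g$,
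$$
\Gamma_c(\Delta_g,\cM_s|_{\Delta_g}\otimes\cL)\simeq0 .
$$
\end{prop}

\begin{proof}
Let $q:\Delta_g\times\R\to\R$ be the projection, and set
$$
\cE=q_!\big(\cK_s|_{\Delta_g\times\R}\otimes(\cL\boxtimes k_\R)\big).
$$
By Lemma~\ref{lem:support}, the map $q$ is proper on the support of the sheaf in parentheses, and $\cE$ vanishes for $t\ll0$.

Covectors of form (B) lie over $\Delta$, which is disjoint from $\Delta_g$. So the restriction to $\Delta_g\times\R$ is non-characteristic. By (S4), (S2), and (S3), an element of $\nss(\cE)$ comes from a covector of form (A) with $\gamma\in\Delta_g$ and $p=p'$. By hypothesis, there are none. Thus $\cE$ is constant on $\R$, and hence zero. Its stalk at $t_0$ is the complex in the statement.
\end{proof}

\section{Closed characteristics}

\subsection{Restricted contact type}

We can now assemble the results of the preceding sections.

\begin{thm}\label{thm:alternative}
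Let $N$ be a closed connected Riemannian manifold of dimension $n\geq 2$. Let $(\Sigma,\alpha)$ be a hypersurface of restricted contact type in $T^*N$ with no contractible closed Reeb orbit. Then there is a constant $B$ such that every nontrivial free homotopy class $g$ of $N$ contains the projection of a closed Reeb orbit of period at most $B\,\ell(g)$.
\end{thm}

\begin{proof}
We use the notation of Section~\ref{s:wrapping}. By Propositions~\ref{prop:Mlipschitz} and~\ref{prop:nonzero}, the sheaf $\cM$ is $A$-Lipschitz and $\cM_\infty$ is a nonzero large local system. By Proposition~\ref{prop:lipschitz}, there is a visible point $(\gamma_1,s_1)$. Let $D$ be the largest distance in $\Pi$ from $\gamma_1$ to a point of the compact set $\Delta$.

Given a nontrivial class $g$, let $\gamma\in\Delta_g$ be represented by a shortest loop in $g$. The initial segments of this loop trace out a path of length $\ell(g)$ in $\Pi$ from $\Delta$ to $\gamma$. So $d(\gamma_1,\gamma)\leq D+\ell(g)$. Set
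$$
s=s_1+1+A\,(D+\ell(g)).
$$
By Proposition~\ref{prop:lipschitz}, the point $(\gamma,s)$ is visible. In other words, the map
$$
\nu_s:\cM_s|_{\Delta_g}\longrightarrow\cM_\infty|_{\Delta_g}
$$
is nonzero on the cohomology of the stalk at $\gamma$. Its target is a large local system. Lemma~\ref{lem:skyscraper}, applied on the manifold $\Delta_g$ with its wrapped skyscraper $\cU_\gamma$, gives
$$
\Gamma_c(\Delta_g,\cM_s|_{\Delta_g}\otimes\cU_\gamma\otimes\omega_{\Delta_g})\not\simeq0 .
$$

By Proposition~\ref{prop:vanishing}, there is a trajectory of period $s$ in the class $g$. It is nonconstant, so it gives a closed Reeb orbit in this class of period at most $s\max h'$. The lengths $\ell(g)$ of nontrivial classes have a positive lower bound. Hence this period is at most $B\,\ell(g)$, with $B$ independent of $g$.
\end{proof}

We will also need the case of a noncompact base. It can be obtained by familiar displacement arguments, but it is quick to deduce from the theorem.

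\begin{lemma}\label{lem:open}
Let $N$ be connected and noncompact, of dimension $n\geq2$. Then every hypersurface of restricted contact type in $T^*N$ has a contractible closed Reeb orbit.
\end{lemma}

\begin{proof}
After a translation as in Section~\ref{s:hamiltonian}, we may assume $\beta=0$. Choose a compact connected domain $N_0\subset N$ with smooth boundary whose interior contains the projection of $\Sigma$. Let $N'$ be the connected sum of the double of $N_0$ with a torus $T^n$, formed within the second copy of $N_0$. Then $N'$ is closed and connected, and $\Sigma$ is of restricted contact type in $T^*N'$.

A loop in the torus summand that is nontrivial in $T^n$ is not freely homotopic into $N_0$, as one sees from the collapse map $N'\to T^n$. So the conclusion of Theorem~\ref{thm:alternative} fails for $N'$. Hence some closed Reeb orbit has projection contractible in $N'$. Collapsing the torus summand and folding the double retracts $N'$ onto $N_0$. The projection is therefore contractible in $N_0\subset N$.
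\end{proof}

\subsection{Weinstein's conjecture}

For a simply connected base, we quote the following.

\begin{thm}[Viterbo~\cite{V97}]\label{thm:viterbo}
If $N$ is closed and simply connected, then every hypersurface of contact type in $T^*N$ carries a closed characteristic.
\end{thm}

\begin{thm}\label{thm:weinstein}
Let $N$ be any connected smooth manifold, and $(\Sigma,\alpha)$ a hypersurface of contact type in $T^*N$. Suppose $\beta=[\lambda|_\Sigma-\alpha]$ vanishes on every loop in $\Sigma$ that is contractible in $T^*N$. Then $\Sigma$ carries a closed characteristic.
\end{thm}

\begin{proof}
If $n=1$, then $\Sigma$ is a circle and is itself a closed characteristic. So assume $n\geq2$.

Let $\Gamma\subset\pi_1(N)$ be the image of $\pi_1(\Sigma)$, and let $N_\Gamma\to N$ be the corresponding covering. Then $\Sigma$ lifts to an embedded hypersurface in $T^*N_\Gamma$, with the same forms $\alpha$ and $\lambda|_\Sigma$. By hypothesis, the homomorphism $\beta:\pi_1(\Sigma)\to\R$ factors through $\Gamma=\pi_1(N_\Gamma)$. So $\beta$ is pulled back from $H^1(N_\Gamma;\R)$, and the lift is of restricted contact type.

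If $N_\Gamma$ is noncompact, apply Lemma~\ref{lem:open}. If $N_\Gamma$ is closed and $\Gamma$ is nontrivial, then either there is a contractible closed Reeb orbit, or Theorem~\ref{thm:alternative} provides a noncontractible one. If $N_\Gamma$ is closed and $\Gamma$ is trivial, apply Theorem~\ref{thm:viterbo}.
\end{proof}

\subsection{Further consequences}

We close by recording what the absence of contractible orbits forces.

\begin{corollary}
Let $N$ be closed and connected, of dimension $n\geq2$. Let $(\Sigma,\alpha)$ be of restricted contact type in $T^*N$ with no contractible closed Reeb orbit.

1) The map $\pi_1(\Sigma)\to\pi_1(N)$ is surjective.

2) The group $\pi_1(N)$ is torsion-free.

3) If $N$ admits a metric of negative sectional curvature, then the number of geometrically distinct closed characteristics of period at most $T$ grows at least exponentially in $T$.
\end{corollary}

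\begin{proof}
1) Let $\Gamma$ be the image. If it had infinite index, then Lemma~\ref{lem:open}, applied to the lift of $\Sigma$ to $T^*N_\Gamma$, would give a contractible orbit. So $\Gamma$ has finite index. By Theorem~\ref{thm:alternative}, it meets every conjugacy class. Pass to the finite quotient of $\pi_1(N)$ by the intersection of the conjugates of $\Gamma$. A finite group is never the union of the conjugates of a proper subgroup, so $\Gamma=\pi_1(N)$.

2) By Theorem~\ref{thm:alternative}, the class of a nontrivial element of finite order would contain a closed Reeb orbit. An iterate of that orbit would be contractible.

3) The number of classes $g$ with $\ell(g)\leq T/B$ grows exponentially~\cite{M}, and each nontrivial one contains a closed Reeb orbit of period at most $T$. Periods of closed Reeb orbits are bounded below by some $T_0>0$. So a single closed characteristic accounts for at most $T/T_0$ of these classes.
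\end{proof}

\end{document}
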